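# Continuity of weak solutions to degenerate Cahn–Hilliard and no-slip thin-film equations in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that energy-dissipating weak solutions of the Cahn–Hilliard equation with degenerate mobility are Hölder continuous for positive times in space dimension $d=2$. This includes the mobility $1-u^2$ with the logarithmic potential. For the thin-film equation with the no-slip mobility $u^3$, we show that solutions with finite entropy dissipation are bounded and continuous, with modulus $\exp(-c|\log r|^{1/6})$. The proof compares the solution at two times and leads to a reverse Hölder inequality in time for the dissipation. In the no-slip case, Bernis' inequalities fail. We recover them up to a logarithm by adding to the dissipation a curvature term weighted by a positive power of a height threshold $h$.

## 1. Introduction

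We study fourth-order equations of the form
$$\partial_t u=\operatorname{div}\{m(u)\nabla(-\Delta u+F'(u))\}\tag{1.1}$$
on $(0,T)\times\mathcal O$, where $\mathcal O$ is a flat two-dimensional torus and the mobility $m$ may vanish. For $m(u)=1-u^2$, this is the degenerate Cahn–Hilliard model of phase separation. For $m(u)=u^n$, it describes the height of a thin viscous film. The exponent $n=1$ corresponds to Hele-Shaw flow and $n=3$ to the no-slip condition, while Navier slip leads to $m(u)=u^3+u^2$.

In one space dimension, finite energy implies Hölder continuity, and the theory initiated by Bernis and Friedman [2] rests on this fact. In higher dimensions, weak solutions were constructed by Elliott and Garcke [8], by Grün [12], and by Dal Passo, Garcke, and Grün [7]. See [5, 16] for recent constructions. For $d=2$, the energy just fails to control the supremum norm. Regularity is known for non-degenerate mobilities (see [4] and the references therein), but in the degenerate case even continuity remained open for three decades.

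The closest result to ours is due to Cornalba, Fischer, and Maringová Kokavcová [6]. By hole-filling in space, they proved Hölder continuity on $\mathbb R^2$ for $F\equiv0$, $m(u)=u^n$, and $2-\sqrt{4/5}<n<3$. This is the range of Grün's multi-dimensional version [13] of the inequalities of Bernis [1]. It excludes linear degeneracy, and hence the standard Cahn–Hilliard mobility. It also excludes the no-slip case, in which Bernis' inequalities are false and, as noted in [6], that method breaks down.

The present work treats both cases. We obtain Hölder continuity for all degeneracy exponents $\frac12<n<3$, with one or two points of degeneracy and with a class of potentials containing the logarithmic one. For $n=3$, we obtain boundedness and continuity with an explicit modulus. We work with solutions in $L^2(0,T;H^2)$, the regularity provided by the entropy estimate. For $2\le n<3$, the result of [6] does not need this assumption.

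Part of our argument resembles a device of Metzger and Grün [17], who constructed solutions to a stochastic thin-film equation. They compensate for the failure of $H^1\subset C^0$ by adding $h^\varepsilon\|\Delta_hu_h\|^2$ to a discrete energy. This keeps the ratio of neighbouring nodal values bounded, so that weights evaluated at different nodes are comparable. Third derivatives are then handled by exhausting the positivity set.

In our setting, $h$ is a threshold for the film height, and we augment the dissipation by $h^{1/4}\|\Delta u\|_2^{9/2}$. The ratio to be controlled is that of the film heights at two times. It need not be bounded, so we estimate the energy carried by the set on which it leaves a fixed range.

The paper is organized as follows. Section 2 lists the assumptions, and Section 3 contains the solution concept and the main result. In Section 4, we bound the energy lost between two times by lower powers of the dissipation. Together with the energy inequality, this gives a reverse Hölder inequality in time. For $n=3$, its constant grows like the power $5/6$ of a logarithm. As this power is less than one, a variant of Gehring's lemma [9, 11] still yields higher integrability. Section 5 converts this into continuity. The variant of Gehring's lemma and the existence of solutions in our class are proved in the appendix.

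**Notation.** We write $\|\cdot\|_q$ for the norm of $L^q(\mathcal O)$. Integrals without a specified domain are taken over $\mathcal O$. For an interval $S$, we denote by $\langle f\rangle_S$ the mean of $f$ over $S$, and by $3S$ the concentric interval of threefold length. Positive constants $c,C$ may change from line to line.

## 2. Notation, preliminaries, and assumptions on the data

The admissible values of $u$ and their distance to the points of degeneracy are described by one of the pairs
$$I=(0,\infty),\quad\delta(r)=r,\qquad\text{or}\qquad I=(-1,1),\quad\delta(r)=1-r^2 .$$
In both cases,
$$|\delta'|\le2,\qquad\delta''\le0,\qquad(\delta')^2-\delta\delta''\ge1 .\tag{2.1}$$
We make the following assumptions.

**(M)** The mobility is continuous on $\overline I$, and one of the following holds.

- **(M1)** $c\,\delta(r)^n\le m(r)\le C(1+|r|)^3\delta(r)^n$ for some $n\in(\frac12,3)$.
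- **(M2)** $I=(0,\infty)$ and $c\,r^3\le m(r)\le Cr^3$. In this case, we set $n=3$.

**(P)** On $I$, we have $mF''=\theta+\sqrt m\,g$ with a constant $\theta\ge0$ and a bounded function $g\in C(\overline I)$. Under (M2), we require $\theta=0$.

**Remark 2.1.** The assumptions cover the following examples.

1. $m(r)=(1-r^2)^n$ with $\frac12<n<3$ and any $F\in C^2([-1,1])$.
2. $m(r)=1-r^2$ or $m(r)=(1-r^2)^2$, with the logarithmic potential given by $F''(r)=\vartheta_0(1-r^2)^{-1}-\vartheta_1$, where $\vartheta_0,\vartheta_1>0$.
3. $m(r)=r^n$ or $m(r)=r^3+r^n$, with $\frac12<n\le3$ and $F\equiv0$.

Let $w\in H^2(\mathcal O)$ take values in $\overline I$. The set $[w\in I]$ is open, and $\nabla w=0$ almost everywhere outside it. We abbreviate $\delta=\delta(w)$. Integrals involving powers of $\delta$ or third derivatives are taken over $[w\in I]$. We call $w$ *admissible* if $w\in H^3_{\rm loc}([w\in I])$ and
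$$D_n(w):=\int\delta^n|\nabla\Delta w|^2<\infty .$$
We also set
$$X(w):=\int\delta^{n-2}|\nabla w|^2|D^2w|^2,\qquad Y(w):=\int\delta^{n-4}|\nabla w|^6,\qquad Z(w):=\int\delta^{n-1}|\Delta w|^3 .$$

To exhaust $[w\in I]$, fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $\eta>0$, the function $\zeta_\eta:=\zeta(\delta(w)/\eta)$ has compact support in $[w\in I]$, and
$$|\nabla\zeta_\eta|\le C\delta^{-1}|\nabla w|\,\mathbf 1_{[\eta<\delta<2\eta]} .\tag{2.2}$$

The first inequality in the next lemma is well known (cf. [15]).

**Lemma 2.2.** *Let $w\in H^2(\mathcal O)$ take values in $\overline I$, and let $0\le\vartheta<1$ and $q\ge4$. Then*
$$\int\delta^{-2}|\nabla w|^4\le C\|\Delta w\|_2^2,\qquad\int\delta^{-2\vartheta}|\nabla w|^q\le C_{q,\vartheta}\|\Delta w\|_2^{q-2\vartheta}.$$

*Proof.* For $w\ge0$ and $\eta>0$, integration by parts gives
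$$\int\frac{|\nabla w|^4}{(w+\eta)^2}=\int\frac{\operatorname{div}(|\nabla w|^2\nabla w)}{w+\eta}\le C\Big(\int\frac{|\nabla w|^4}{(w+\eta)^2}\Big)^{1/2}\|D^2w\|_2 .$$
Since $\|D^2w\|_2=\|\Delta w\|_2$, the first inequality follows as $\eta\searrow0$. If $I=(-1,1)$, we apply this argument to $1\pm w$. The second inequality follows from the first, Hölder's inequality with exponents $1/\vartheta$ and $1/(1-\vartheta)$, and the bound $\|\nabla w\|_p\le C_p\|\Delta w\|_2$ for $p<\infty$. ∎

We shall also use the Brezis–Gallouet inequality [3] in the following form: if $\|w\|_{H^1}\le R$, then
$$\|w\|_\infty^2\le C_R\log(e+\|\Delta w\|_2).\tag{2.3}$$

## 3. Weak solutions and the main result

**Definition 3.1.** A function $u$ with values in $\overline I$ is a *weak solution* of (1.1) if the following holds.

1. $u\in C([0,T];L^2)\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$.
2. There is a set $\mathcal T\subset(0,T)$ of full measure such that $u(t)$ is admissible for $t\in\mathcal T$. Moreover,
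$$D(t):=\int m(u(t))|\nabla\Delta u(t)|^2+\theta\|\Delta u(t)\|_2^2$$
belongs to $L^1(0,T)$.
3. Set $\mathbf j:=\sqrt{m(u)}\,\nabla\Delta u-g(u)\nabla u$ on $[u\in I]$ and $\mathbf j:=0$ elsewhere, and let $J:=\sqrt{m(u)}\,\mathbf j$. Then $\partial_tu+\operatorname{div}J=\theta\Delta u$ in the sense of distributions.
4. With $E(t):=\frac12\|\nabla u(t)\|_2^2$, we have for all $s<t$ in $\mathcal T$
$$E(t)+\frac12\int_s^tD\,d\tau\le E(s)+\|g\|_{L^\infty}^2\int_s^tE\,d\tau .\tag{3.1}$$

Our main result reads as follows.

**Theorem 3.2.** *Let (M) and (P) hold, and let $u$ be a weak solution. Then $u$ is continuous on $(0,T)\times\mathcal O$. For every compact interval $K\subset(0,T)$, there are constants $c,C>0$, depending on $u$ and $K$, such that*
$$|u(t,x)-u(t',x')|\le\begin{cases}C\,r^{c}&\text{under (M1)},\\[2pt] C\exp\big(-c\,|\log r|^{1/6}\big)&\text{under (M2)},\end{cases}$$
*whenever $t,t'\in K$ and $r:=|x-x'|+|t-t'|^{1/4}\in(0,1)$. In particular, $u$ is bounded on $K\times\mathcal O$, and $[u\in I]$ is open in space-time.*

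The usual non-degenerate approximation [8, 12] produces solutions in this class. Let $G$ be the entropy density, defined by $G''=1/m$ and $G(\frac12)=G'(\frac12)=0$.

**Proposition 3.3.** *Assume (M), (P), and $g\ge-C\sqrt m$. Let $u_0\in H^1(\mathcal O)$ take values in $\overline I$ and satisfy $\int G(u_0)<\infty$. Then, for every $T>0$, there is a weak solution with $u(0)=u_0$.*

The proof is given in the appendix. The condition on $g$ holds in all examples of Remark 2.1. The entropy condition is void for $n<2$. For $m(r)=r^3$, it means $\int u_0^{-1}<\infty$.

**Remark 3.4.** For $n\ge3$, a conditional counterexample to Hölder continuity is described in [6]. It has infinite entropy and is therefore consistent with Theorem 3.2.

From now on, we fix a weak solution $u$. Constants may depend on the data and on $\|u\|_{L^\infty(0,T;H^1)}$. We put
$$k:=e+\|\Delta u\|_2\in L^2(0,T),\qquad\mathcal D:=D+k\in L^1(0,T),\qquad L:=\log\mathcal D\ge1 .$$
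By (2.3) and $m(r)\le C(1+|r|)^6$, we have on $\mathcal T$
$$\|u\|_\infty^2\le CL,\qquad D_n(u)+\|\mathbf j\|_2^2\le C\mathcal D,\qquad\|J\|_2^2\le CL^3\mathcal D .\tag{3.2}$$

**Lemma 3.5.** *Let $\Gamma\in C^2(\mathbb R)$ have a compactly supported second derivative, and let $\varphi\in H^1(\mathcal O)$ and $\omega\in W^{1,\infty}(\mathcal O)$. Then, for all $s<t$,*
$$\int\varphi\,\big\{\Gamma(\omega u(t))-\Gamma(\omega u(s))\big\}=\int_s^t\!\!\int J\cdot\nabla\big(\varphi\omega\Gamma'(\omega u)\big)+\theta\Delta u\,\varphi\omega\Gamma'(\omega u)\;d\tau .$$

*Proof.* The identity holds for the spatial mollifications $u_r$ and $J_r$. By Ladyzhenskaya's inequality and (3.2), we have $u\in L^4(0,T;W^{1,4})$ and $J\in L^{4/3}(0,T;L^2)$. The mollifications converge in these spaces, and hence $\Gamma'(\omega u_r)\to\Gamma'(\omega u)$ in $L^4(0,T;W^{1,4})$. Multiplication is continuous from $H^1\times W^{1,4}$ to $H^1$, so the test functions converge in $L^4(0,T;H^1)$. Finally, $\Delta u_r\to\Delta u$ in $L^2(0,T;L^2)$, and $u_r\to u$ in $L^2$ at every time. ∎

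## 4. A priori estimates

### 4.1. Weighted interpolation inequalities

We first prove Bernis' inequalities in two dimensions for his full one-dimensional range $\frac12<n<3$. As in [1, 13, 14], the task is to combine integrations by parts into a positive quadratic form.

At points with $\nabla w\ne0$, we choose an orthonormal frame $e_1=\nabla w/|\nabla w|$, $e_2$, and write
$$\alpha=e_1\cdot D^2w\,e_1,\qquad\beta=e_2\cdot D^2w\,e_2,\qquad\gamma=e_1\cdot D^2w\,e_2 .$$

**Lemma 4.1.** *Let $w$ be admissible, let $\psi,\Lambda$ be locally Lipschitz on $I$, and let $\nu\in\mathbb R$. The field*
$$V:=\psi(w)|\nabla w|^2\big\{(1-\nu)D^2w\nabla w+\nu\Delta w\nabla w\big\}+\Lambda(w)|\nabla w|^4\nabla w$$
*satisfies $\operatorname{div}V=\psi|\nabla w|^2\nabla w\cdot\nabla\Delta w+|\nabla w|^2Q$ almost everywhere on $[w\in I]$, where*
$$Q=\psi\{3\alpha^2+\beta^2+4\nu\alpha\beta+4(1-\nu)\gamma^2\}+|\nabla w|^2\{(\psi'+5\Lambda)\alpha+(\nu\psi'+\Lambda)\beta\}+\Lambda'|\nabla w|^4 .$$
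*If $|\psi|+\delta|\Lambda|\le C\delta^{\sigma_0}$ for some $\sigma_0\in(0,1)$, then $\int\zeta_\eta\operatorname{div}V\to0$ as $\eta\searrow0$.*

*Proof.* The formula follows from the product rule and the identities
$$\begin{aligned}\operatorname{div}(|\nabla w|^2D^2w\nabla w)&=|\nabla w|^2(\nabla w\cdot\nabla\Delta w+3\alpha^2+\beta^2+4\gamma^2),\\ \operatorname{div}(|\nabla w|^2\Delta w\nabla w)&=|\nabla w|^2(\nabla w\cdot\nabla\Delta w+3\alpha^2+\beta^2+4\alpha\beta),\\ \operatorname{div}(|\nabla w|^4\nabla w)&=|\nabla w|^4(5\alpha+\beta).\end{aligned}$$
By (2.2),
$$\Big|\int\nabla\zeta_\eta\cdot V\Big|\le C\int_{[\eta<\delta<2\eta]}|D^2w|^2+\delta^{2\sigma_0-2}|\nabla w|^8+\delta^{\sigma_0-2}|\nabla w|^6 .$$
The integrand belongs to $L^1([w\in I])$ by Lemma 2.2, so the right-hand side tends to zero. ∎

For $\psi\ge0$, $\nu=\frac15$, and $\Lambda=-\frac15\psi'$, the middle term of $Q$ vanishes, and
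$$Q\ge\tfrac12\psi|D^2w|^2-\tfrac15\psi''|\nabla w|^4 .\tag{4.1}$$
Furthermore, for every $n$,
$$Z(w)\le C\big(X(w)+D_n(w)\big).\tag{4.2}$$
Indeed, by (2.2),
$$\int\zeta_\eta\delta^{n-1}|\Delta w|^3=-\int\nabla w\cdot\nabla\big(\zeta_\eta\delta^{n-1}|\Delta w|\Delta w\big)\le CX+CX^{1/2}D_n^{1/2}.$$

**Lemma 4.2.** *Let $\frac12<n<3$. Every admissible $w$ satisfies $X(w)+Y(w)+Z(w)\le C(n)D_n(w)$.*

*Proof.* We choose $\psi$ with $0\le\psi\le\delta^{n-2}$, together with $\Lambda$ and $\nu$, such that
$$Q\ge c(n)\,\psi\,\big(|D^2w|^2+\delta^{-2}|\nabla w|^4\big).\tag{4.3}$$
For $2<n<3$, we take $\psi=\delta^{n-2}$ in (4.1) and use (2.1).

For $\frac12<n\le2$ and $R>0$, we take
$$\psi=\min\{\delta^{n-2},R\delta^{1/4}\},\qquad\Lambda=-\tfrac3{10}\,\psi\,\delta'/\delta,\qquad\nu=\tfrac35 .$$
Then $\psi'=\sigma\psi\delta'/\delta$ with $\sigma\in\{n-2,\frac14\}$. Writing $\xi=\delta'|\nabla w|^2/\delta$, we find
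$$\frac Q\psi=3\alpha^2+\beta^2+\tfrac{12}5\alpha\beta+(\sigma-\tfrac32)\alpha\xi+\tfrac35(\sigma-\tfrac12)\beta\xi+\tfrac3{10}(1-\sigma)\xi^2+\tfrac85\gamma^2-\tfrac3{10}\frac{\delta''}\delta|\nabla w|^4 .$$
The quadratic form in $(\alpha,\beta,\xi)$ has the leading principal minors
$$3,\qquad\tfrac{39}{25},\qquad\tfrac4{25}\big(\sigma+\tfrac32\big)\big(\tfrac9{20}-\sigma\big).$$
They are positive for both values of $\sigma$. Together with (2.1), this gives (4.3) with a constant independent of $R$.

In both cases, Young's inequality yields
$$\operatorname{div}V\ge c\,\psi\big(|\nabla w|^2|D^2w|^2+\delta^{-2}|\nabla w|^6\big)-C\delta^n|\nabla\Delta w|^2 .$$
We multiply by $\zeta_\eta$, integrate, and let $\eta\searrow0$ by means of Lemma 4.1. If $n\le2$, we then let $R\to\infty$. This bounds $X+Y$, and (4.2) bounds $Z$. ∎

### 4.2. The augmented dissipation

For $n=3$, the natural weight is $\psi(r)=r$, and the last term in (4.1) disappears. Logarithmic corrections are to be expected at this exponent (cf. [10]). We capture them with the augmented dissipation
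$$D^h(w):=D_3(w)+h^{1/4}\|\Delta w\|_2^{9/2}.$$

**Lemma 4.3.** *Let $I=(0,\infty)$ and $n=3$. If $w$ is admissible, $0<h\le e^{-8}$, and $\|w\|_\infty\le1/h$, then*
$$X(w)+Z(w)\le C|\log h|\,D^h(w),\qquad Y(w)\le C|\log h|^2D^h(w).$$

*Proof.* Let $\varepsilon=1/|\log h|\le\frac18$, so that $h^{-\varepsilon}=e$. Set
$$X_\varepsilon=\int w^{1-\varepsilon}|\nabla w|^2|D^2w|^2,\qquad Y_\varepsilon=\int w^{-1-\varepsilon}|\nabla w|^6 .$$
By Lemma 2.2, $Y_\varepsilon$ is finite. Lemma 4.1 and (4.1) with $\psi(r)=r^{1-\varepsilon}$ give
$$\tfrac12X_\varepsilon+\tfrac{\varepsilon(1-\varepsilon)}5Y_\varepsilon\le D_3(w)^{1/2}\Big(\int w^{-1-2\varepsilon}|\nabla w|^6\Big)^{1/2}.$$
We split the last integral at the height $h$ and apply Lemma 2.2 with $\vartheta=\frac34$:
$$\int w^{-1-2\varepsilon}|\nabla w|^6\le eY_\varepsilon+h^{1/4}\int w^{-3/2}|\nabla w|^6\le eY_\varepsilon+Ch^{1/4}\|\Delta w\|_2^{9/2}.$$
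Young's inequality now yields $X_\varepsilon+\varepsilon Y_\varepsilon\le C\varepsilon^{-1}D^h(w)$. Since $w^{-\varepsilon}\ge1/e$, this proves the bounds on $X$ and $Y$. The bound on $Z$ follows from (4.2). ∎

Under (M2), we apply the lemma to $u(t)$, $t\in\mathcal T$, with $h=\mathcal D^{-18}(1+\|u\|_\infty)^{-1}$. Then $D^h\le C\mathcal D$ and $|\log h|\le CL$. Since $\int|\nabla u|^4|D^2u|\le X^{1/2}Y^{1/2}$, we obtain
$$Z(u)\le CL\mathcal D,\qquad Y(u)\le CL^2\mathcal D,\qquad\int|\nabla u|^4|D^2u|\le CL^{3/2}\mathcal D .\tag{4.4}$$

### 4.3. The energy difference between two times

Convexity gives $E(s)-E(t)\le\int\Delta u(s)\,(u(t)-u(s))$. This cannot be used directly, because the mobilities at different times are not comparable. Under (M1), it suffices to apply convexity separately to layers of values on which $\delta$ is almost constant.

**Proposition 4.4.** *Let (M1) hold, and set $\mu:=(1+\|u\|_\infty)^{3/2}$. For $s<t$ in $\mathcal T$,*
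$$E(s)-E(t)\le C\int_s^t\mu(\tau)\big\{\mathcal D(s)^{1/2}\mathcal D(\tau)^{1/2}+\mathcal D(s)^{1/3}\mathcal D(\tau)^{2/3}\big\}\,d\tau .$$

*Proof.* The function $y(r)=\int_{1/2}^r\delta^{-1}$ maps $I$ diffeomorphically onto $\mathbb R$. Choose $\rho\in C_c^\infty((-1,1))$ with $\sum_{i\in\mathbb Z}\rho^2(\cdot-i)=1$. Let $T_i\in C^\infty(\mathbb R)$ satisfy $T_i'=\rho(y-i)$ on $I$ and $T_i'=0$ elsewhere.

Since $|d\log\delta/dy|=|\delta'|\le2$, the function $\delta$ is comparable to a constant $\delta_i$ on $\operatorname{supp}T_i'$, uniformly in $i$. These supports have bounded overlap, and $|T_i'|+\delta_i|T_i''|+\delta_i^2|T_i'''|\le C$.

Let $w=u(s)$ and $\varphi_i=\Delta T_i(w)\in H^1(\mathcal O)$. The function $\varphi_i$ vanishes unless $w\in\operatorname{supp}T_i'$, and
$$|\varphi_i|\le C\Big(|\Delta w|+\frac{|\nabla w|^2}{\delta}\Big),\qquad|\nabla\varphi_i|\le C\Big(|\nabla\Delta w|+\frac{|\nabla w||D^2w|}\delta+\frac{|\nabla w|^3}{\delta^2}\Big).$$
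Lemmas 2.2 and 4.2 therefore give
$$\sum_i\Big(\delta_i^n\|\nabla\varphi_i\|_2^2+\delta_i^{n-1}\|\varphi_i\|_3^3+\theta\|\varphi_i\|_2^2\Big)\le C\mathcal D(s).\tag{4.5}$$

We have $E=\frac12\sum_i\|\nabla T_i(u)\|_2^2$. By convexity and Lemma 3.5,
$$\begin{aligned}E(s)-E(t)&\le\sum_i\int\varphi_i\,\{T_i(u(t))-T_i(u(s))\}\\&=\sum_i\int_s^t\!\!\int T_i'(u)J\cdot\nabla\varphi_i+T_i''(u)\varphi_i\,J\cdot\nabla u+\theta T_i'(u)\varphi_i\Delta u\;d\tau .\end{aligned}$$
On $A_i:=[u(\tau)\in\operatorname{supp}T_i']$, we have $|J|\le C\mu\delta_i^{n/2}|\mathbf j|$. Since $\frac n2-1=\frac{n-1}3+\frac{n-4}6$, the $i$-th spatial integral is bounded in absolute value by
$$C\mu\|\mathbf j\|_{L^2(A_i)}\Big(\delta_i^{\frac n2}\|\nabla\varphi_i\|_2+\delta_i^{\frac{n-1}3}\|\varphi_i\|_3\,\big\|\delta(u)^{\frac{n-4}6}\nabla u\big\|_{L^6(A_i)}\Big)+C\theta\|\varphi_i\|_2\|\Delta u\|_{L^2(A_i)} .$$
We sum over $i$, using Hölder's inequality with the exponents $(2,2)$ and $(2,3,6)$. The claim follows from (4.5), (3.2), and Lemma 4.2 at time $\tau$. ∎

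For $n=3$, this argument combined with (4.4) would lose a full power of $L$, which is too much for Lemma A.1 below. We therefore localize in the ratio of the two film heights instead.

**Proposition 4.5.** *Let (M2) hold, and set $B_1:=L^{3/2}\mathcal D$ and $B_2:=L^2\mathcal D$. For $s<t$ in $\mathcal T$,*
$$E(s)-E(t)\le C\big(B_1(s)+B_1(t)\big)^{1/3}\,\mathcal I,\qquad\mathcal I:=\int_s^t\mathcal D(\tau)^{1/2}\big(B_2(s)+B_2(\tau)\big)^{1/6}d\tau .$$

*Proof.* Let $w=u(s)$ and $v=u(t)$. On $[w>0]$, we define
$$z_\tau:=u(\tau)/w,\qquad z:=z_t,\qquad\mathbf d:=w\nabla z=\nabla v-z\nabla w .$$
The cut-off $\zeta_\eta$ is formed with $w$. We shall apply Lemma 3.5 with $\omega=1/\max\{w,\eta\}$. This function is Lipschitz continuous and equals $1/w$ on $\operatorname{supp}\zeta_\eta$.

On $[z_\tau\le4]$, we have
$$|J(\tau)|\le Cw^{3/2}|\mathbf j(\tau)|,\qquad|\nabla w|+w|\nabla z_\tau|\le Cw^{1/6}f_\tau,\tag{4.6}$$
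where $f_\tau:=w^{-1/6}|\nabla w|+u(\tau)^{-1/6}|\nabla u(\tau)|$, with each term set to zero where the respective height vanishes. By (4.4), $\|f_\tau\|_6\le C(B_2(s)+B_2(\tau))^{1/6}$.

**Step 1: Truncated convexity.** Let $a:\mathbb R\to[0,1]$ be smooth with $a=1$ on $(-\infty,2]$ and $a=0$ on $[3,\infty)$, and put $\Gamma(r)=ra(r)$. On $[w>0]$,
$$\tfrac12|\nabla w|^2-\tfrac12|\nabla v|^2\le\nabla w\cdot\big(\nabla w-a(z)\nabla v\big)=\nabla w\cdot\nabla\big(w-w\Gamma(z)\big)+za'(z)\nabla w\cdot\mathbf d .$$
We multiply by $\zeta_\eta$ and integrate by parts. The term containing $\nabla\zeta_\eta$ is bounded by $C\int_{[\eta<w<2\eta]}|\nabla w|^2$, which tends to zero. With $U:=[w>0,\ 2<z<3]$, we obtain
$$E(s)-E(t)\le\limsup_{\eta\searrow0}\int\zeta_\eta\,w\Delta w\,(\Gamma(z)-1)+C\int_U|\nabla w||\mathbf d| .\tag{4.7}$$

**Step 2: The first term.** Since $\Gamma(z_s)=1$, Lemma 3.5 shows that the first integral in (4.7) equals
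$$\int_s^t\!\!\int J\cdot\nabla\big(\zeta_\eta\Delta w\,\Gamma'(z_\tau)\big)\,d\tau .$$
The integrand vanishes where $z_\tau>3$. By (2.2) and (4.6), it is bounded by
$$C|\mathbf j|\big(w^{3/2}|\nabla\Delta w|+w^{2/3}|\Delta w|f_\tau\big).$$
By Hölder's inequality, (3.2), and (4.4), the first term in (4.7) is therefore at most
$$C\int_s^t\|\mathbf j\|_2\big(D_3(w)^{1/2}+Z(w)^{1/3}\|f_\tau\|_6\big)\,d\tau\le CB_1(s)^{1/3}\,\mathcal I .$$

**Step 3: The size of $U$.** Let $\chi\in C_c^\infty((1,4))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[2,3]$. Consider
$$N(\tau):=\int\zeta_\eta^3\,w^{1/2}\chi(z_\tau)^3 .$$
Then $N(s)=0$. By Lemma 3.5, $N$ is absolutely continuous, and
$$N'=\int J\cdot\nabla\big(\zeta_\eta^3w^{-1/2}(\chi^3)'(z_\tau)\big).$$
Using $|(\chi^3)'|+|(\chi^3)''|\le C\chi$ together with (2.2) and (4.6), we get
$$N'\le C\int|\mathbf j|\,f_\tau\,\zeta_\eta w^{1/6}\chi(z_\tau)\le C\|\mathbf j\|_2\|f_\tau\|_6N^{1/3}.$$
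We divide by $(N+\varepsilon)^{1/3}$, integrate in time, and let $\varepsilon\searrow0$ and then $\eta\searrow0$. This yields
$$\Big(\int_Uw^{1/2}\Big)^{2/3}\le C\,\mathcal I .\tag{4.8}$$

**Step 4: The gradient of the ratio.** We use an inequality of Kato type for the $6$-Laplacian. The field $A(p):=|p|^4p$ satisfies
$$(A(p)-A(q))\cdot(p-q)\ge\tfrac12(|p|^4+|q|^4)|p-q|^2\ge c|q|^3|p-q|^3 .$$
Let $H_l(r):=\int_0^r\xi^l\mathbf 1_{(2,3)}(\xi)\,d\xi$ for $l\in\{0,5\}$, and let $\tilde z:=v/(w+\varepsilon)$ with $\varepsilon>0$. The field $H_0(\tilde z)A(\nabla v)-H_5(\tilde z)A(\nabla w)$ belongs to $W^{1,1}(\mathcal O)$, so its divergence has integral zero. As $H_0$ and $H_5$ are bounded, it follows that
$$\int_{[2<\tilde z<3]}\frac{(A(\nabla v)-A(\tilde z\nabla w))\cdot(\nabla v-\tilde z\nabla w)}{w+\varepsilon}\le C\int|\nabla v|^4|D^2v|+|\nabla w|^4|D^2w| .$$
Letting $\varepsilon\searrow0$, we infer from Fatou's lemma and (4.4) that
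$$\int_Uw^{-1}|\nabla w|^3|\mathbf d|^3\le C\big(B_1(s)+B_1(t)\big).\tag{4.9}$$
Finally, Hölder's inequality, (4.8), and (4.9) give
$$\int_U|\nabla w||\mathbf d|\le\Big(\int_Uw^{-1}|\nabla w|^3|\mathbf d|^3\Big)^{1/3}\Big(\int_Uw^{1/2}\Big)^{2/3}\le C\big(B_1(s)+B_1(t)\big)^{1/3}\mathcal I .$$
Inserting this and Step 2 into (4.7) proves the claim. ∎

### 4.4. Higher integrability in time

**Proposition 4.6.** *There is $\varepsilon>0$ such that*
$$\mathcal D\exp(\varepsilon L^{1-\kappa})\in L^1_{\rm loc}((T_0,T_1))\tag{4.10}$$
*holds with $(T_0,T_1)=(0,T)$ and $\kappa=\frac56$. If (M1) holds and $u$ is bounded on $(T_0,T_1)\times\mathcal O$ for a subinterval $(T_0,T_1)$, then (4.10) holds on that subinterval with $\kappa=0$ and some $\varepsilon>0$.*

*Proof.* Let $S$ be an interval with $3S\subset(T_0,T_1)$, and let $M:=\langle\mathcal D^{3/4}\rangle_{3S}^{4/3}\ge e$. We have $L\le(1+\log_+(\mathcal D/M))\log M$. For $p\ge0$ and $0\le q<\frac34$, this gives
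$$L^p\mathcal D^q\le C(\log M)^pM^q\big(1+(\mathcal D/M)^{3/4}\big),$$
and hence
$$\langle L^p\mathcal D^q\rangle_{3S}\le C(\log M)^pM^q .\tag{4.11}$$

Let $s,t\in\mathcal T$ lie in the left and the right third of $3S$, respectively. By (3.1),
$$\int_SD\,d\tau\le2(E(s)-E(t))+C|S| .$$
We insert Proposition 4.4 or 4.5, enlarge the domain of the $\tau$-integral to $3S$, and average over $s$ and $t$. After division by $|S|$, the energy difference is bounded by a sum of products of means as in (4.11). In each product, the exponents $q$ are at most $\frac23$ and add up to one.

Under (M2), the exponents $p$ add up to $\frac12+\frac13=\frac56$. Under (M1), they add up to $\frac34$, because $\mu\le CL^{3/4}$. If in addition $u$ is bounded, then $\mu\le C$ and no logarithm occurs. Recalling that $\mathcal D=D+k$ and $k\ge e$, we obtain in all cases
$$\langle\mathcal D\rangle_S\le C_0M(\log M)^\kappa+C_0\langle k\rangle_{3S},\tag{4.12}$$
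with $C_0$ independent of $S$. Since $k\in L^2(0,T)$, Lemma A.1 applies. ∎

## 5. Passage to pointwise estimates

*Proof of Theorem 3.2.* Let $K$ be a compact interval of positive length, and suppose that (4.10) holds in a neighbourhood of $K$ for some $\kappa\in[0,1)$. We write
$$\varpi(r):=\exp(-c|\log r|^{1-\kappa}),$$
where $c>0$ may decrease finitely many times. By (3.2), Lemma 4.2, and (4.4),
$$\|J-\theta\nabla u\|_2^2+\|\nabla u\|_6^6\le CL^3\mathcal D+\|\delta(u)\|_\infty^{4-n}Y(u)\le CL^4\mathcal D .\tag{5.1}$$

**Step 1: Dissipation on short intervals.** Let $0<r\le r_0:=\min\{e^{-1},|K|^{1/4}\}$, and let $S\subset K$ be a closed interval of length $r^4$. Where $\mathcal D\le r^{-2}$, we have $L^4\mathcal D\le Cr^{-3}$. Where $\mathcal D>r^{-2}$, we have $L^4\le C\varpi(r)\exp(\varepsilon L^{1-\kappa})$. Hence (4.10) yields
$$\int_SL^4\mathcal D\,d\tau\le C\varpi(r).\tag{5.2}$$

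**Step 2: Estimates at scale $r$.** Let $u_r=\varrho_r*u$ be the spatial mollification at scale $r$. It is continuous on $[0,T]\times\mathcal O$. In two dimensions, $\|\nabla\varrho_r\|_2\le Cr^{-2}$. For all $s,t\in S$ and $r'\in\{r/2,r\}$, the equation, (5.1), and (5.2) therefore give
$$\|u_{r'}(t)-u_{r'}(s)\|_\infty\le Cr^{-2}\int_S\|J-\theta\nabla u\|_2\,d\tau\le C\varpi(r).\tag{5.3}$$
By (5.1) and (5.2), there is also a time $s_*\in S$ with $r^4\|\nabla u(s_*)\|_6^6\le C\varpi(r)$. Morrey's inequality implies
$$\|u_{r'}(s_*)-u(s_*)\|_\infty+r\|\nabla u_r(s_*)\|_\infty\le Cr^{2/3}\|\nabla u(s_*)\|_6\le C\varpi(r).\tag{5.4}$$

**Step 3: Summation over scales.** Every $t\in K$ lies in such an interval $S$. Thus (5.3) and (5.4) give
$$\sup_{t\in K}\|u_r(t)-u_{r/2}(t)\|_\infty\le C\varpi(r).$$
Since $\kappa<1$,
$$\sum_{i\ge0}\varpi(2^{-i}r)\le\varpi(r)^{1/2}\sum_{i\ge0}\varpi(2^{-i})^{1/2}\le C\varpi(r)^{1/2}.$$
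Consequently, $u_{2^{-i}r}$ converges uniformly on $K\times\mathcal O$. So $u$ is continuous there, and $|u-u_r|\le C\varpi(r)$ after decreasing $c$.

Now let $|x-x'|\le r$ and $|t-t'|\le r^4$, and choose $S$ containing $t$ and $t'$. We replace $u$ by $u_r$, pass to the time $s_*$ by (5.3), and apply (5.4). This gives
$$|u(t,x)-u(t',x')|\le C\varpi(r).$$
For $r_0<r<1$, the same estimate follows from the boundedness of $u$.

**Step 4: The two cases.** By Proposition 4.6, Steps 1–3 apply with $\kappa=\frac56$. This proves continuity in all cases, as well as the modulus claimed under (M2). Under (M1), we now know that $u$ is bounded in a neighbourhood of $K\times\mathcal O$. The second part of Proposition 4.6 allows us to repeat Steps 1–3 with $\kappa=0$, for which $\varpi(r)=r^c$. ∎

## 6. Conclusion

In two space dimensions, weak solutions in the sense of Definition 3.1 are continuous for the standard degenerate Cahn–Hilliard models and for the Hele-Shaw, Navier-slip, and no-slip thin-film equations. The argument uses only two-sided bounds on the mobility and an energy inequality that is global in space.

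The exponents $n\le\frac12$ and $n>3$, potentials with power-law singularities, and the dimension $d=3$ are not covered. We also do not know whether solutions with finite entropy are Hölder continuous for $n=3$, and we do not claim that the exponent $\frac16$ is optimal.

## Appendix A. Auxiliary results

The following lemma is proved by the method of [9, 11], keeping track of the size of the constant.

**Lemma A.1.** *Let $0\le\kappa<1$, let $e\le\mathcal D\in L^1(T_0,T_1)$, and let $0\le k\in L^2(T_0,T_1)$. Suppose that (4.12) holds, with $M=\langle\mathcal D^{3/4}\rangle_{3S}^{4/3}$, whenever $3S\subset(T_0,T_1)$. Then there is $\varepsilon=\varepsilon(C_0,\kappa)>0$ such that $\mathcal D\exp(\varepsilon(\log\mathcal D)^{1-\kappa})\in L^1_{\rm loc}((T_0,T_1))$.*

*Proof.* We extend $\mathcal D$ by zero. For small $r\in(0,1)$, let $K_r:=[T_0+r,T_1-r]$ and $\lambda\ge\lambda_r:=e+3\|\mathcal D\|_{L^1}/r$.

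Almost every point of $K_r\cap[\mathcal D>\lambda]$ is the centre of a largest interval $S$ with $\langle\mathcal D\rangle_S=\lambda$. On larger concentric intervals the mean is smaller. Moreover, $3S\subset K_{r/2}$ because $|S|\le r/3$. By Vitali's covering lemma, there are countably many such intervals $S_i$ for which the $3S_i$ are disjoint and
$$\int_{K_r\cap[\mathcal D>\lambda]}\mathcal D\le15\lambda\sum_i|S_i| .$$

Put $b(\lambda):=\lambda/(8C_0(\log\lambda)^\kappa)$. For each $S_i$, we have $M\le\lambda$. Hence (4.12) implies that $\langle k\rangle_{3S_i}\ge\lambda/(2C_0)$ or $M\ge4b(\lambda)$. In these two cases, respectively,
$$|S_i|\le C\lambda^{-2}\int_{3S_i}k^2\qquad\text{or}\qquad|S_i|\le b(\lambda)^{-3/4}\int_{3S_i\cap[\mathcal D>b(\lambda)]}\mathcal D^{3/4}.$$
Therefore,
$$\int_{K_r\cap[\mathcal D>\lambda]}\mathcal D\le15\lambda\,b(\lambda)^{-3/4}\int_{K_{r/2}\cap[\mathcal D>b(\lambda)]}\mathcal D^{3/4}+\frac C\lambda\|k\|_{L^2}^2 .\tag{A.1}$$

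Let $\phi(\lambda):=\exp(\varepsilon(\log\lambda)^{1-\kappa})$ with $0<\varepsilon\le\frac12$. For $\lambda\ge e$, we have $\phi(\lambda)\le\lambda^{1/2}$ and
$$b'(\lambda)\ge\frac{1-\kappa}{8C_0(\log\lambda)^\kappa},\qquad\text{whence}\qquad\lambda\phi'(\lambda)\le C\varepsilon\,\phi(\lambda)\,b'(\lambda).$$
Furthermore, $b(\lambda)<\mathcal D$ implies $\phi(\lambda)\le C\phi(\mathcal D)$. This is clear for $\lambda\le\mathcal D$. For $\lambda>\mathcal D$, it follows from
$$(\log\lambda)^{1-\kappa}-(\log\mathcal D)^{1-\kappa}\le\frac{\log(\lambda/\mathcal D)}{(\log\lambda)^\kappa}\le\frac{\log(8C_0(\log\lambda)^\kappa)}{(\log\lambda)^\kappa}\le8C_0 .$$

For $N\ge e$, set $\Psi(r):=\int_{K_r}\mathcal D\,\phi(\min\{\mathcal D,N\})$. We multiply (A.1) by $\phi'(\lambda)$ and integrate over $\lambda_r<\lambda<N$. Fubini's theorem and the identity $\int_0^{\mathcal D}b^{-3/4}\,db=4\mathcal D^{1/4}$ give
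$$\Psi(r)\le C_1\varepsilon\,\Psi(r/2)+\phi(\lambda_r)\|\mathcal D\|_{L^1}+C\|k\|_{L^2}^2\le C_1\varepsilon\,\Psi(r/2)+C_2r^{-1/2}.$$
This estimate is trivially true if $N\le\lambda_r$. The constant $C_1$ depends only on $C_0$ and $\kappa$, and $C_2$ is independent of $r$ and $N$.

We choose $\varepsilon$ with $C_1\varepsilon\le\frac12$. Since $\Psi$ is bounded, iteration yields $\Psi(r)\le4C_2r^{-1/2}$. It remains to let $N\to\infty$. ∎

*Proof of Proposition 3.3.* We follow [8, 12]. Extend $m$ by zero and $g$ by its boundary values to $\mathbb R$. For $\varepsilon\in(0,1)$, let $m_\varepsilon:=\varepsilon+\min\{m,1/\varepsilon\}$, and let $G_\varepsilon$ be the corresponding entropy density. Then $g\ge-C\sqrt{m_\varepsilon}$, the integrals $\int G_\varepsilon(u_0)$ are bounded, and $\operatorname{dist}(r,\overline I)^2\le2\varepsilon G_\varepsilon(r)$.

Consider the uniformly parabolic problem
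$$\partial_tu_\varepsilon+\operatorname{div}\big\{m_\varepsilon(u_\varepsilon)\nabla\Delta u_\varepsilon-\sqrt{m_\varepsilon(u_\varepsilon)}\,g(u_\varepsilon)\nabla u_\varepsilon\big\}=\theta\Delta u_\varepsilon,\qquad u_\varepsilon(0)=u_0 .$$
Its coefficients are bounded and continuous. Testing the Fourier–Galerkin approximations with their negative Laplacian and applying the Aubin–Lions lemma yields a solution $u_\varepsilon\in L^2(0,T;H^3)\cap H^1(0,T;H^{-1})$.

Testing with $-\Delta u_\varepsilon$ gives (3.1), with $m_\varepsilon$ in place of $m$, for all $0\le s<t\le T$. Testing with $G_\varepsilon'(u_\varepsilon)$ gives
$$\frac d{dt}\int G_\varepsilon(u_\varepsilon)+\|\Delta u_\varepsilon\|_2^2\le C\|\nabla u_\varepsilon\|_2^2 .$$
By Gronwall's lemma and conservation of mass, we obtain the following bounds, uniformly in $\varepsilon$:

- $u_\varepsilon$ is bounded in $L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$;
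- $\mathbf q_\varepsilon:=\sqrt{m_\varepsilon(u_\varepsilon)}\,\nabla\Delta u_\varepsilon$ is bounded in $L^2((0,T)\times\mathcal O)$;
- $\partial_tu_\varepsilon$ is bounded in $L^2(0,T;W^{-1,3/2})$, since $m$ grows at most polynomially.

By the Aubin–Lions–Simon lemma [18], a subsequence converges to some $u$ in $C([0,T];L^2)\cap L^2(0,T;W^{1,4})$, and in $W^{1,4}$ at almost every time. We may also assume that $\mathbf q_\varepsilon\rightharpoonup\mathbf q$ and $\Delta u_\varepsilon\rightharpoonup\Delta u$ in $L^2$. The entropy bound shows that $u$ takes values in $\overline I$.

For $\chi\in C_c^\infty(I)$, we can pass to the limit in the sense of distributions in
$$\nabla\big(\chi(u_\varepsilon)\Delta u_\varepsilon\big)=\chi(u_\varepsilon)\,m_\varepsilon(u_\varepsilon)^{-1/2}\mathbf q_\varepsilon+\chi'(u_\varepsilon)\Delta u_\varepsilon\nabla u_\varepsilon .$$
We use countably many functions $\chi$ which equal one on compact intervals exhausting $I$. For almost every $t$, it follows that $\nabla\Delta u=m(u)^{-1/2}\mathbf q$ on the open set $[u(t)\in I]$. By interior elliptic regularity, $u(t)$ is admissible.

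Finally, $\sqrt{m_\varepsilon(u_\varepsilon)}\to\sqrt{m(u)}$ in $L^2$, and the limit vanishes outside $[u\in I]$. Hence the fluxes converge weakly in $L^1$ to $J$. Inequality (3.1) and the integrability of $D$ follow from weak lower semicontinuity and the convergence of the energies at almost every time. ∎
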